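\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title{Mahler Equations for Independent Dilations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The conjecture of Loxton and van der Poorten is proved over an arbitrary field and in any number of variables: a power series which satisfies Mahler equations in two multiplicatively independent bases is rational. More generally, the algebras of Mahler series for any number of pairwise independent bases are linearly disjoint over the rational functions. The same holds for dilation matrices with pairwise coprime determinants, which need not commute. The proofs are elementary and develop a comparison of degrees used by Olphert and Power for the filters of biscaled wavelets. The method also reduces intertwined matrix filters to constants, and it shows that compactly supported scaling vectors for two independent integer dilations of $\bR^d$ are splines.
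\end{abstract}

\maketitle

\section{Introduction}

A Mahler equation in base $k$ is a linear functional equation
\begin{equation}\label{e:mahler}
f_0(x)F(x)+f_1(x)F(x^k)+\dots+f_m(x)F(x^{k^m})=0
\end{equation}
for a formal power series $F$, where the $f_i$ are polynomials, not all zero. Such equations hold for the generating series of sequences produced by finite automata, and for the infinite products formed from wavelet filters. Each equation involves the powers of one dilation. The subject of this paper is what happens when several independent dilations are present together.

Recall that integers $k,l\ge 2$ are multiplicatively independent if $\log k/\log l$ is irrational. Cobham \cite{Cob} showed that a sequence which is automatic in two such bases is eventually periodic. Semenov \cite{Sem} treated automatic arrays, and Bell \cite{Bel} treated regular sequences. Loxton and van der Poorten \cite{vdP} conjectured that a series with Mahler equations in two such bases is rational. After partial results, such as those of Zannier \cite{Zan}, this was proved for one variable in characteristic zero by Adamczewski and Bell \cite{AB}, and again by Sch\"afke and Singer \cite{SS}. In the same setting Adamczewski, Dreyfus, Hardouin and Wibmer \cite{ADHW} showed that two nonrational Mahler series in independent bases are algebraically independent. For series whose coefficients are algebraic numbers, Adamczewski and Faverjon \cite{AF} extended this to any number of pairwise independent bases.

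These proofs depend on characteristic zero, through reduction modulo well chosen primes, analytic continuation or transcendence theory. To our knowledge the conjecture has remained open in positive characteristic, and its form for several variables has not been treated. The theorems of Cobham and Bell do not settle positive characteristic, since Mahler series there need not be regular (Example \ref{x:regular}).

Our starting point is in wavelet theory. Olphert and Power \cite{OP} observed that a scaling function for two commuting dilations has two filters, tied by an intertwining relation. For matrix filters and the dilations $x\mapsto x^k$, $x\mapsto x^l$ this relation reads
\begin{equation}\label{e:intertwine}
M_k(x^l)M_l(x)=M_l(x^k)M_k(x).
\end{equation}
They proved that their relation is very rigid for polynomial filters \cite[Lemma 6.1]{OP}. The reason is that a dilation multiplies an extreme degree, whereas a filter only adds to it. We apply this comparison, not to the filters themselves, but to the linear relations among the translates $F(\zeta x)$ by roots of unity. One dilation produces such relations. The other forces their degrees either to be bounded or to grow too fast.

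The main result is Theorem \ref{t:main}. It says that, \emph{over any field and in any number of variables, the algebras of Mahler series for pairwise multiplicatively independent bases are linearly disjoint over the rational functions}. The conjecture follows at once, as does the algebraic independence of transcendental Mahler series in such bases (Theorem \ref{t:cobham}). Linear disjointness is the appropriate statement in characteristic $p$, where a Mahler series in base $p$ can be algebraic without being rational. Theorem \ref{t:matrix} gives the same conclusion for dilation matrices with pairwise coprime determinants.

Two further results concern the relation \eqref{e:intertwine} itself. Theorem \ref{t:filters} shows that all its invertible rational solutions come from constant ones. For one variable in characteristic zero this is due to Sch\"afke and Singer \cite{SS}. Theorem \ref{t:spline} deduces that a compactly supported scaling vector for two independent integer dilations of $\bR^d$ consists of splines. The case of a single function on the line was studied by Dai, Sun and Zhang \cite{DSZ}.

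Some natural questions are left open. We do not determine exactly which pairs of dilation matrices are rigid, and we say nothing about the values of Mahler series.

The proofs are self-contained, apart from a standard property of truncated powers in Section \ref{s:spline}. The coset decomposition of Lemma \ref{l:coset} is familiar, both as the polyphase form of a filter and as the sectioning of a Mahler series. Independence statements akin to Lemma \ref{l:generic} occur in Mahler's method; see \cite{AF}. Lemma \ref{l:eigen} uses an argument of the type found in Bergman and Lenstra \cite{BL}.

\section{Mahler Systems}

This section fixes the terminology and introduces the degree of a relation, which is the quantity to be compared.

\subsection{Preliminaries}
Let $K$ be a field of characteristic $p\ge0$ and let $x=(x_1,\dots,x_d)$. Linear independence of series in $K[[x]]$ is understood over $K(x)$. It is unaffected by enlarging $K$, as one sees by expanding a relation along a $K$-basis of the larger field. We may therefore assume in all proofs up to the end of Section \ref{s:main} that $K$ is algebraically closed.

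By a \emph{dilation matrix} we mean a $d\times d$ matrix $A$ of nonnegative integers whose eigenvalues all have modulus greater than $1$. It defines the substitution $\sigma_A:x^m\mapsto x^{Am}$, which is an injective endomorphism of $K[[x]]$ and of its fraction field. The \emph{base} $k\ge2$ is the matrix $kI$, for which $\sigma_AF=F(x^k)$ with $x^k=(x_1^k,\dots,x_d^k)$.

Let $T=(K^\times)^d$, and call a point of $T$ \emph{scalar} if its coordinates are equal. The \emph{translate} of $F$ by $\zeta\in T$ is $F(\zeta x)$. Define $\zeta^A\in T$ by $(\zeta^A)^m=\zeta^{Am}$ for $m\in\bZ^d$. Checking on monomials gives
\begin{equation}\label{e:translate}
(\sigma_AF)(\zeta x)=\sigma_A\bigl[F(\zeta^Ax)\bigr].
\end{equation}

\begin{defn}
A series $F\in K[[x]]$ is a \emph{Mahler series} for $A$ if the iterates $\sigma_A^jF$, $j\ge0$, span a finite dimensional space over $K(x)$. A \emph{Mahler system} for $A$ is a column $Y=(Y_1,\dots,Y_n)$ of linearly independent series whose span over $K(x)$ is mapped into itself by $\sigma_A$.
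\end{defn}

For a base $k$ the first condition is equivalent to an equation \eqref{e:mahler}. Any finite independent set of Mahler series can be extended to a Mahler system by adjoining some of their iterates. Sums and products of Mahler series for $A$ are again Mahler series for $A$.

Given $A$, fix a norm on $\bR^d$ and a number $\lambda>1$ such that $|Am|\ge\lambda|m|$ for all $m$. This is possible because $A^{-1}$ has spectral radius less than $1$. For a base $k$ we take the $\ell^1$ norm and $\lambda=k$. The \emph{degree} of a Laurent polynomial, or of a matrix of them, is the largest norm of an exponent that occurs. It is subadditive on products and is unchanged by translation.

\begin{defn}
Let $G$ be a column of series. Its \emph{relation degree} $\delta(G)$ is the least degree of a nonzero row $f$ of Laurent polynomials with $fG=0$. If the entries of $G$ are linearly independent we set $\delta(G)=\infty$.
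\end{defn}

\begin{lem}\label{l:coset}
There is a constant $c$, depending only on $A$ and the norm, such that $\delta(\sigma_AG)\ge\lambda\delta(G)-c$ for every column $G$.
\end{lem}

\begin{proof}
Choose representatives $e$ for the cosets of $A\bZ^d$ in $\bZ^d$, and let $c$ bound their norms. Suppose that $f\,\sigma_AG=0$ with $f\ne0$, and write $f=\sum_e x^e\sigma_Af_e$. The series $x^e\sigma_A(f_eG)$ have their exponents in different cosets, so $f_eG=0$ for each $e$. Some $f_e$ is nonzero, and $\lambda\deg f_e\le\deg f+c$.
\end{proof}

In particular $\sigma_A$ preserves linear independence. If $Y$ is a Mahler system then $\sigma_AY$ is thus a second basis for the span of $Y$. Hence there are a nonzero polynomial $b$ and a polynomial matrix $M$ such that
\begin{equation}\label{e:system}
b\,Y=M\,\sigma_AY,\qquad \det M\ne0.
\end{equation}

\section{Translates of a Mahler System}

We now obtain lower bounds for the degrees of relations among products of translates. Let $Y$ be a Mahler system of length $n$ for $A$. For a finite family $\zeta=(\zeta_\omega)_{\omega\in\Omega}$ of points of $T$ put
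\[
Y_\zeta=\bigotimes_{\omega\in\Omega}Y(\zeta_\omega x),\qquad \delta_Y(\zeta)=\delta(Y_\zeta).
\]
Thus $Y_\zeta$ lists the $n^{|\Omega|}$ products $\prod_\omega Y_{j_\omega}(\zeta_\omega x)$. Write $\zeta^A$ for the family $(\zeta_\omega^A)$. The next lemma is the comparison of degrees described in the introduction.

\begin{lem}\label{l:growth}
There is a constant $C\ge0$, depending on $Y$ and $|\Omega|$ but not on $\zeta$, such that
\[
\delta_Y(\zeta)-C\ \ge\ \lambda\bigl(\delta_Y(\zeta^A)-C\bigr).
\]
\end{lem}

\begin{proof}
Suppose that $fY_\zeta=0$ with $f\ne0$. Multiply by $\prod_\omega b(\zeta_\omega x)$ and use \eqref{e:system} and \eqref{e:translate} to get
\[
f\,\Bigl(\bigotimes_\omega M(\zeta_\omega x)\Bigr)\,\sigma_A\bigl(Y_{\zeta^A}\bigr)=0 .
\]
The tensor product has nonzero determinant. So this is a nontrivial relation for $\sigma_A(Y_{\zeta^A})$, of degree at most $\deg f+|\Omega|\deg M$. By Lemma \ref{l:coset},
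\[
\deg f+|\Omega|\deg M\ \ge\ \lambda\delta_Y(\zeta^A)-c .
\]
Take $C=(c+|\Omega|\deg M)/(\lambda-1)$.
\end{proof}

\subsection{Grids of translates}
The lemma is useful once we have a family with $\delta_Y(\zeta)>C$. We need such families in a product form. Fix $\rho,s\ge1$ and let $\Omega=\{1,\dots,s\}^\rho$. Given points $t=(t_{i,a})$ of $T$, with $1\le i\le\rho$ and $1\le a\le s$, define the \emph{grid} $\zeta(t)$ by
\[
\zeta_\omega=t_{1,\omega_1}t_{2,\omega_2}\cdots t_{\rho,\omega_\rho},\qquad\omega\in\Omega .
\]

\begin{lem}\label{l:generic}
For each $D$ there is a polynomial $Q$ in the coordinates of $t$ such that $\delta_Y(\zeta(t))>D$ whenever $Q(t)\ne0$. Moreover $Q$ does not vanish identically on the families $t$ of scalar points.
\end{lem}

\begin{proof}
First let the $t_{i,a}$ be scalar indeterminates, so that each $\zeta_\omega$ is a monomial in them and all series lie in $K[t][[x]]$. We show by induction on $\Omega'\subseteq\Omega$ that the entries of $\bigotimes_{\omega\in\Omega'}Y(\zeta_\omega x)$ are linearly independent over $K[t,x]$. This is trivial if $\Omega'$ is empty. Otherwise fix $\eta\in\Omega'$ and write a relation as
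\[
\sum_jG_j\,Y_j(\zeta_\eta x)=0,
\]
where each $G_j$ is a $K[t,x]$-linear combination of the entries of the product over $\Omega'\setminus\{\eta\}$.

Give $t_{i,a}$ weight $1$ if $a\ne\eta_i$. Give all other variables, including $x$, weight $0$. Every term of $Y(\zeta_\eta x)$ then has weight $0$. For $\omega\ne\eta$ the monomial $\zeta_\omega$ has positive weight, so $Y(\zeta_\omega x)$ has only finitely many terms of each weight. Consequently the part $G_{j,e}$ of $G_j$ of weight $e$ is a polynomial, and
\[
\sum_jG_{j,e}\,Y_j(\zeta_\eta x)=0 .
\]
Substitute $x/\zeta_\eta$ for $x$ and take the coefficient of any Laurent monomial in $t$. The result is a polynomial relation among the $Y_j(x)$, which must be trivial. Thus every $G_{j,e}$ vanishes. So every $G_j$ vanishes, and the induction hypothesis applies.

Now let the $t_{i,a}$ be general points of $T$. A relation of degree at most $D$ for $Y_{\zeta(t)}$ is a nonzero solution of a linear system with finitely many unknowns, whose coefficients are polynomials in the coordinates of $t$. We have shown that the columns of this system are independent when the $t_{i,a}$ are scalar indeterminates. Some maximal minor is therefore nonzero in that case, and we take it for $Q$.
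\end{proof}

\section{Impossibility of Relations Between Independent Dilations}\label{s:main}

In this section we show that a relation between Mahler series for different dilations would give relations of low degree among the translates of one of them. The lower bounds of the last section then rule this out.

Let $Y$ be a Mahler system of length $n$ for $A$. For $1\le i\le\rho$ let $Z^{(i)}$ be a Mahler system of length $n_i$ for a dilation matrix $A_i$. Suppose that
\begin{equation}\label{e:relation}
H_1Y_1+\dots+H_nY_n=0,\qquad H_n\ne0,
\end{equation}
where each $H_j$ is a $K[x]$-linear combination of the entries of $Z^{(1)}\otimes\dots\otimes Z^{(\rho)}$.

\begin{lem}\label{l:upper}
Under this assumption there is an $s$ with the following property. If $t$ and the integers $m_1,\dots,m_\rho\ge0$ satisfy
\[
t_{i,a}^{\,A_i^{m_i}}=1\qquad(1\le i\le\rho,\ 1\le a\le s),
\]
then $\delta_Y(\zeta(t))$ is finite. If each $A_i$ is a base $k_i$, then
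\[
\delta_Y(\zeta(t))\le C_1\max_ik_i^{m_i},
\]
where $C_1$ is independent of $t$ and of the $m_i$.
\end{lem}

\begin{proof}
Put $S=s^\rho$ and $\nu=(n_1+\dots+n_\rho)s^{\rho-1}$. Since $\nu\log(\rho S+1)=o(S)$ as $s\to\infty$, we can fix $s$ so that
\[
E:=(\rho S+1)^\nu(n-1)^S<n^S .
\]

Let $U^{(i)}=\sigma_{A_i}^{m_i}Z^{(i)}$. Iterating \eqref{e:system} for $Z^{(i)}$ gives $b_iZ^{(i)}=M_iU^{(i)}$, with a nonzero polynomial $b_i$ and a polynomial matrix $M_i$. In the case of bases $\deg M_i=O(L)$, where $L=\max_i k_i^{m_i}$. After multiplying \eqref{e:relation} by $b_1\cdots b_\rho$ we may therefore regard each $H_j$ as a combination of the entries of $U^{(1)}\otimes\dots\otimes U^{(\rho)}$. Its coefficients are polynomials, of degree $O(L)$ in the case of bases.

By \eqref{e:translate}, $U^{(i)}$ is invariant under translation by each $t_{i,a}$. Hence $U^{(i)}(\zeta_\omega x)$ does not depend on the coordinate $\omega_i$. As $i$ and $\omega$ vary, the entries of these columns can thus be listed as $\nu$ series $u_1,\dots,u_\nu$.

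Let $H=\prod_\omega H_n(\zeta_\omega x)$, which is nonzero. The entries of $HY_{\zeta(t)}$ are the $n^S$ products
\[
\prod_{\omega\in\Omega}(H_nY_{j_\omega})(\zeta_\omega x).
\]
In each factor with $j_\omega=n$ replace $H_nY_n$ by $-\sum_{j<n}H_jY_j$, and expand. Every entry becomes a polynomial combination of the series
\[
u_1^{e_1}\cdots u_\nu^{e_\nu}\prod_{\omega\in\Omega}Y_{j_\omega}(\zeta_\omega x),
\qquad e_1+\dots+e_\nu=\rho S,\quad j_\omega<n .
\]
There are at most $E$ of these. The matrix of coefficients thus has more rows than columns. By Cramer's rule it is annihilated on the left by a nonzero row $f$ whose nonzero entries are, up to sign, minors of order at most $E$. Then $HfY_{\zeta(t)}=0$, and so $fY_{\zeta(t)}=0$. In the case of bases the coefficients have degree $O(L)$, and since $s$ is fixed so does $f$.
\end{proof}

\begin{thm}\label{t:main}
Let $K$ be any field and let $k_1,\dots,k_r\ge2$ be pairwise multiplicatively independent. For each $i$ let $\mathcal Y_i$ be a finite set of Mahler series in $K[[x_1,\dots,x_d]]$ for the base $k_i$ which is linearly independent over $K(x)$. Then the products
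\[
F_1F_2\cdots F_r,\qquad (F_1,\dots,F_r)\in\mathcal Y_1\times\dots\times\mathcal Y_r,
\]
are linearly independent over $K(x)$.
\end{thm}

\begin{proof}
We may assume that each $\mathcal Y_i$ is a Mahler system. We use induction on $r$, the case $r=1$ being trivial.

For a prime $q$ and an integer $k\ge2$ let
\[
w_q(k)=\frac{\ord_q(k)\log q}{\log k}.
\]
The numbers $w_q(k)$ have sum $1$ over $q$, and two integers give the same numbers only if they are multiplicatively dependent. If $p>0$, order the bases so that $w_p(k_r)$ is the largest of the $w_p(k_i)$. Put $k=k_r$ and $\rho=r-1$. For each $i\le\rho$ there is a prime $q_i$ with
\[
w_{q_i}(k_i)>w_{q_i}(k),
\]
and $q_i\ne p$ by the choice of ordering. Note that $q_i$ divides $k_i$, and that
\[
\theta:=\max_{i\le\rho}\frac{w_{q_i}(k)}{w_{q_i}(k_i)}<1 .
\]

Suppose that the products satisfy a nontrivial relation. Write it in the form $\sum_jH_jY_j=0$, with $Y=\mathcal Y_r$ and $Z^{(i)}=\mathcal Y_i$. By induction some $H_j$ is nonzero, so after renumbering we have \eqref{e:relation}. Let $s$ be given by Lemma \ref{l:upper}, and let $C$ be given by Lemma \ref{l:growth} for $|\Omega|=s^\rho$.

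Since $q_i\ne p$, there are infinitely many roots of unity in $K$ whose order is a power of $q_i$. By Lemma \ref{l:generic} we can therefore choose an integer $e$ and scalar points $t^0_{i,a}$, of order dividing $q_i^e$, such that
\[
\delta_Y(\zeta(t^0))\ge C+1 .
\]
Let $m\ge1$. Choose scalar points $t_{i,a}$, of order dividing $q_i^{\,e+m\ord_{q_i}(k)}$, with $t_{i,a}^{k^m}=t^0_{i,a}$. This can be done because the part of $k$ prime to $q_i$ permutes the roots of unity of each $q_i$-power order. Then $\zeta(t)^{k^m}=\zeta(t^0)$, and $m$ applications of Lemma \ref{l:growth} give
\begin{equation}\label{e:lower}
\delta_Y(\zeta(t))\ge k^m .
\end{equation}

On the other hand the order of $t_{i,a}$ divides $k_i^{m_i}$, where
\[
m_i=\left\lceil\frac{e+m\ord_{q_i}(k)}{\ord_{q_i}(k_i)}\right\rceil .
\]
Here $k_i^{m_i}\le k_i^{e+1}k^{\theta m}$. So Lemma \ref{l:upper} gives $\delta_Y(\zeta(t))=O(k^{\theta m})$ as $m\to\infty$, which contradicts \eqref{e:lower}.
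\end{proof}

None of the lemmas required the dilations to commute, and we also have the following.

\begin{thm}\label{t:matrix}
The conclusion of Theorem \ref{t:main} remains true when the bases are replaced by dilation matrices $A_1,\dots,A_r$ whose determinants are pairwise coprime.
\end{thm}

\begin{proof}
Order the matrices so that $p$ does not divide $\det A_i$ for $i\le\rho=r-1$, and put $A=A_r$. As before we argue by induction, assume \eqref{e:relation}, and fix $s$ and $C$.

For $i\le\rho$ let $\Theta_i$ be the union over $m$ of the groups $\{\zeta\in T:\zeta^{A_i^m}=1\}$. The $m$th group is the full character group of $\bZ^d/A_i^m\bZ^d$. The exponents of a given nonzero polynomial are distinct modulo $A_i^m\bZ^d$ when $m$ is large, because $A_i^{-m}\to0$. By the linear independence of characters the polynomial cannot vanish on $\Theta_i$. Thus each $\Theta_i$ is Zariski dense, and so is any product of these groups. Lemma \ref{l:generic} now provides $t_{i,a}\in\Theta_i$ such that $\zeta=\zeta(t)$ satisfies $\delta_Y(\zeta)>C$.

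By Lemma \ref{l:upper}, $\delta_Y(\zeta)$ is finite. The points $\zeta_\omega$ have order dividing some integer $N$ prime to $\det A$. Since $A$ is invertible modulo $N$, we have $\zeta^{A^m}=\zeta$ for some $m\ge1$. Lemma \ref{l:growth} then gives
\[
\delta_Y(\zeta)-C\ge\lambda^m\bigl(\delta_Y(\zeta)-C\bigr),
\]
which is impossible.
\end{proof}

\section{Rationality and Algebraic Independence}

We next read off the conjecture of Loxton and van der Poorten, together with its algebraic independence form, and give some examples.

\begin{thm}\label{t:cobham}
Let $K$ be any field. Let $A_1,\dots,A_r$ be pairwise multiplicatively independent bases, or dilation matrices with pairwise coprime determinants.

(i) A series in $K[[x]]$ which is a Mahler series for two of the $A_i$ is rational.

(ii) If $F_i$ is a Mahler series for $A_i$ and is transcendental over $K(x)$, for each $i$, then $F_1,\dots,F_r$ are algebraically independent over $K(x)$.

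(iii) If $K$ is finite and the $A_i$ are bases, none of them a power of $p$, then in (ii) it is enough that no $F_i$ be rational.
\end{thm}

\begin{proof}
If $F$ is not rational then $\{1,F\}$ is independent. The relation $1\cdot F-F\cdot1=0$ then contradicts Theorem \ref{t:main} or Theorem \ref{t:matrix}, which proves (i). For (ii) apply these theorems to the sets $\{1,F_i,\dots,F_i^D\}$, with $D$ arbitrary.

For (iii) let $\kappa=|K|$. If $F$ is algebraic then the series $F(x^{\kappa^j})=F^{\kappa^j}$ lie in a finite extension of $K(x)$, so $F$ is a Mahler series for the base $\kappa$. This base is independent of each $A_i$. By (i), each nonrational $F_i$ is therefore transcendental.
\end{proof}

\begin{example}\label{x:regular}
An array $a:\bN^d\to K$ is \emph{$k$-regular} if the arrays $m\mapsto a(k^em+b)$, with $e\ge0$ and $b\in\{0,\dots,k^e-1\}^d$, span a space of finite dimension $n$ over $K$. The generating series of a basis then form a column with $Y(x)=M(x)Y(x^k)$ for a polynomial matrix $M$. If $F$ is the generating series of $a$, the $n+1$ series $F(x),\dots,F(x^{k^n})$ lie in the span of the entries of $Y(x^{k^n})$. So $F$ is a Mahler series, as Becker \cite{Bec} observed for $d=1$. Hence an array which is regular in two independent bases has a rational generating series. For fields of coefficients this extends Bell's theorem \cite{Bel} to every dimension.

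Mahler series form a strictly larger class. Let $d=1$ and $p\ne2$, and take
\[
F=\prod_{j\ge0}(1-x^{2^j})^{-1}.
\]
Passing $e$ times to the coefficients of even index turns $F$ into $F\cdot g_e/(1-x)^e$, where $g_e$ is a polynomial with $g_e(1)\ne0$. These series are independent over $K$, so $F$ is not $2$-regular.
\end{example}

\begin{example}
The hypotheses on matrices cannot simply be dropped. Let $F_k(y)=\sum_jy^{k^j}$, a nonrational Mahler series for the base $k$. The dilation matrices $\diag(2,3)$ and $\diag(2,5)$ generate a free abelian group of rank two, but $F_2(x_1)$ is a Mahler series for both. The matrices $\diag(2,1)$ and $\diag(1,3)$, of the kind considered in \cite{OP}, have coprime determinants but have $1$ as an eigenvalue. The separable series $F_2(x_1)F_3(x_2)$ satisfies a Mahler equation for each of them.
\end{example}

\section{The Intertwining Relation for Matrix Filters}

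We now return to \eqref{e:intertwine}. A pair of filters need not have a full set of power series solutions, so we compare degrees on the filters directly.

Let $K$ be algebraically closed, let $k,l$ be multiplicatively independent, and let $M_k,M_l\in GL_n(K(x))$ satisfy \eqref{e:intertwine}. On the space $V=K(x)^n$ of rows define
\[
\Phi_kv=v(x^k)M_k(x),\qquad \Phi_lv=v(x^l)M_l(x).
\]
The relation says that these maps commute. For $u=k^al^b$ with $a,b\ge0$ put $\Phi_u=\Phi_k^a\Phi_l^b$. Then $\Phi_uv=v(x^u)M_u(x)$, where the matrices $M_u$ satisfy $M_{uw}(x)=M_u(x^w)M_w(x)$.

Choose a prime $q\ne p$ dividing $kl$, and let $\Theta$ be the group of points of $T$ whose order is a power of $q$. For $\zeta\in\Theta$ choose $u=k^al^b$ with $\zeta^u=1$ and set
\[
R_\zeta(x)=M_u(\zeta x)^{-1}M_u(x).
\]
The identity for $M_{uw}$ shows that this does not depend on $u$, and that for every $w=k^al^b$
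\begin{equation}\label{e:R}
M_w(\zeta x)R_\zeta(x)=R_{\zeta^w}(x^w)M_w(x).
\end{equation}
Also $R_{\zeta\eta}(x)=R_\zeta(\eta x)R_\eta(x)$. Thus $\Theta$ acts $K$-linearly on $V$ by $\zeta\cdot v=v(\zeta x)R_\zeta(x)$, and \eqref{e:R} becomes
\begin{equation}\label{e:commute}
\zeta\cdot\Phi_wv=\Phi_w(\zeta^w\cdot v).
\end{equation}

Write a rational matrix $R$ as a polynomial matrix over a common denominator, in lowest terms. Its \emph{height} $h(R)$ is the largest total degree among the denominator and the entries of the numerator. The height is subadditive on products and is invariant under translation. Moreover $h(R(x^w))=w\,h(R)$. Indeed the finite map $x\mapsto x^w$ preserves the codimension of a common zero set, and so introduces no common factor.

\begin{lem}\label{l:bounded}
The heights $h(R_\zeta)$, $\zeta\in\Theta$, are bounded.
\end{lem}

\begin{proof}
The integers $k^{\ord_q(l)}$ and $l^{\ord_q(k)}$ are distinct. Call them $u>w$, and let $e=\ord_q(u)=\ord_q(w)$. By \eqref{e:R}, both $u\,h(R_{\zeta^u})$ and $w\,h(R_{\zeta^w})$ differ from $h(R_\zeta)$ by a bounded amount. So there is a constant $c$ such that
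\[
u\,h(R_{\zeta^u})\le w\,h(R_{\zeta^w})+c\qquad(\zeta\in\Theta).
\]
Let $\Theta_m$ be the finite group of points of order dividing $q^m$. Both $\zeta\mapsto\zeta^u$ and $\zeta\mapsto\zeta^w$ map $\Theta_{m+e}$ onto $\Theta_m$. The maximum height on $\Theta_m$ is therefore at most $c/(u-w)$.
\end{proof}

\begin{lem}\label{l:eigen}
The space $V$ has a basis over $K(x)$ consisting of eigenvectors for $\Theta$.
\end{lem}

\begin{proof}
We first control denominators. Let $\mathcal O$ be the ring of Laurent polynomials. For each prime element $\pi$ of $\mathcal O$, taken up to units, let $\mathcal O_\pi$ be its local ring. A \emph{lattice} is a family $L=(L_\pi)$ of free $\mathcal O_\pi$-submodules of $V$ of rank $n$, with $L_\pi=\mathcal O_\pi^n$ for all but finitely many $\pi$. Sums and intersections are taken componentwise. For $L\subseteq L'$ let $[L':L]$ be the sum of the lengths of the modules $L'_\pi/L_\pi$.

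The group $\Theta$ acts on lattices and preserves this index. Let $\mathcal F$ be the orbit of $L_0=(\mathcal O_\pi^n)$. If $f$ is the denominator of $R_\zeta$ then $\zeta\cdot L_0\subseteq f^{-1}L_0$. So by Lemma \ref{l:bounded} there is a constant $c$ with
\[
[L+L':L]=[L':L\cap L']\le c\qquad(L,L'\in\mathcal F).
\]

For a nonempty finite sum $P$ of members of $\mathcal F$ let $\mu(P)=\max_{L\in\mathcal F}[L:P\cap L]$. This integer does not increase when $P$ is enlarged. Let $\mu_0$ be its least value, and call $P$ \emph{large} if $\mu(P)=\mu_0$. For large $P$ put
\[
\mathcal F(P)=\{L\in\mathcal F:[L:P\cap L]=\mu_0\},\qquad P_*=\sum_{L\in\mathcal F(P)}P\cap L .
\]
If $P\subseteq P'$ are large and $L\in\mathcal F(P')$, then $L\in\mathcal F(P)$ and $P'\cap L=P\cap L$. Hence $P\cap L\subseteq P'_*\subseteq P_*$. It follows that $[P_*:P'_*]$ is at most $c$ times the number of summands of $P$, whatever $P'$ may be. The lattices $P_*$ form a downward directed family, so this family has a least member. Being unique, that member is invariant under $\Theta$.

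Let $\Lambda\subseteq V$ be the intersection of the components of this invariant lattice. Then $\Lambda$ is invariant, and $g\mathcal O^n\subseteq\Lambda\subseteq g^{-1}\mathcal O^n$ for some nonzero polynomial $g$. For $v\in\Lambda$ the rows $g\,(\zeta\cdot v)$ have Laurent polynomial entries and bounded height. So the orbit of $v$ spans a finite dimensional space over $K$. The action of $\Theta$ on this space is diagonalisable, because $\Theta$ is abelian and its elements have finite order, nonzero in $K$. Since $\Lambda$ spans $V$ over $K(x)$, the lemma follows.
\end{proof}

\begin{thm}\label{t:filters}
Let $K$ be algebraically closed, let $k,l$ be multiplicatively independent, and let $M_k,M_l\in GL_n(K(x_1,\dots,x_d))$ satisfy \eqref{e:intertwine}. Then there are $N\ge1$ and $G\in GL_n(K(x))$ such that
\[
G(x^k)M_k(x^N)G(x)^{-1}\quad\text{and}\quad G(x^l)M_l(x^N)G(x)^{-1}
\]
are constant matrices.
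\end{thm}

\begin{proof}
Distinct monomials define distinct characters of $\Theta$. Hence a rational function which is an eigenvector for translation by $\Theta$ is a constant multiple of a Laurent monomial, as one sees from its reduced numerator and denominator.

Let $v_1,\dots,v_n$ be a basis of eigenvectors, with characters $\chi_1,\dots,\chi_n$. By \eqref{e:commute}, $\Phi_wv_i$ is an eigenvector with character $\chi_i^w$. So in the expansion
\[
\Phi_wv_i=\sum_jf^{(w)}_{ij}v_j
\]
each nonzero coefficient is a multiple of a monomial, whose character is $\chi_i^w\chi_j^{-1}$. At least one coefficient is nonzero. Taking $w=k,k^2,\dots$ we see that the powers $\chi_i^{k^a}$ fall into finitely many classes modulo monomial characters. Thus there are $N\ge1$ and $\alpha_i\in\bZ^d$ with $\chi_i(\zeta)^N=\zeta^{\alpha_i}$ for all $i$ and $\zeta$. It follows that
\[
f^{(w)}_{ij}(x^N)=c^{(w)}_{ij}\,x^{w\alpha_i-\alpha_j},\qquad c^{(w)}_{ij}\in K .
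\]
Let $G$ be the matrix with rows $x^{-\alpha_i}v_i(x^N)$. Substituting $x^N$ for $x$ in the expansion gives $G(x^w)M_w(x^N)=(c^{(w)}_{ij})\,G(x)$. Take $w=k$ and $w=l$.
\end{proof}

\section{Scaling Vectors for Two Dilations}\label{s:spline}

Finally we apply the last theorem to wavelet theory. A finite family $\phi_1,\dots,\phi_n$ of compactly supported distributions on $\bR^d$ is a \emph{scaling vector} for $k$ if each $\phi_j(\cdot/k)$ is a finite linear combination of integer translates of $\phi_1,\dots,\phi_n$. No orthogonality or stability is assumed. Box splines with integer directions are scaling functions for every $k$, so splines must be allowed in any conclusion.

We use one standard fact \cite[Chapter I]{BHR}. Suppose that $w_1,\dots,w_m$ span $\bR^d$ and lie in an open half-space. Then the operator $\partial_{w_1}\cdots\partial_{w_m}$ has a fundamental solution, the truncated power, which is a polynomial on each component of the complement of the hyperplanes spanned by the $w_i$.

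\begin{thm}\label{t:spline}
Let $\phi_1,\dots,\phi_n$ be a scaling vector on $\bR^d$ for two multiplicatively independent integers $k$ and $l$. Then there is a finite union of rational affine hyperplanes such that each $\phi_j$ is a polynomial on each component of its complement.
\end{thm}

\begin{proof}
The Fourier transforms $\hat\phi_j$ are entire. Let $\mathcal K$ be the field of quotients of trigonometric polynomials with rational frequencies, and let $Y$ be a basis for the span of the $\hat\phi_j$ over $\mathcal K$. The substitutions $\xi\mapsto k\xi$ and $\xi\mapsto l\xi$ are automorphisms of $\mathcal K$, and they map this span injectively into itself. Thus
\[
Y(k\xi)=M_kY(\xi),\qquad Y(l\xi)=M_lY(\xi),
\]
with invertible matrices that are rational in $x_j=e^{-i\xi_j/N_0}$ for some $N_0$. Computing $Y(kl\xi)$ in two ways gives \eqref{e:intertwine}. By Theorem \ref{t:filters} the span has a basis $H$ with $H(k\xi)=C_0H(\xi)$, where $C_0$ is constant.

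Write $H$ as a column of entire functions over an entire denominator, and let $g$ be the lowest homogeneous part of that denominator. When $g(\xi)\ne0$ there is a Laurent expansion $H(z\xi)=\sum_mz^mH_m(\xi)$ at $z=0$. The $H_m$ are rational, with powers of $g$ as denominators. Since $k^mH_m=C_0H_m$, only finitely many of them are nonzero. So $H$ is rational, with a homogeneous denominator.

Let $\phi$ be one of the $\phi_j$. We have found a nonzero homogeneous polynomial $P$ and a nonzero trigonometric polynomial $Q$ such that $QP\hat\phi$ is a finite sum of terms $f_v(\xi)e^{-i\langle v,\xi\rangle}$, with polynomials $f_v$. The points $v$ and the frequencies of $Q$ lie in some lattice $\Gamma=N_1^{-1}\bZ^d$. Let $\psi$ be the compactly supported distribution with $\hat\psi=P\hat\phi$. The difference operator with symbol $Q$ maps $\psi$ to a distribution supported in $\Gamma$. It therefore annihilates $\chi\psi$ for every smooth $\Gamma$-periodic $\chi$ which vanishes near $\Gamma$. As the transform of $\chi\psi$ is entire, $\chi\psi=0$. Hence $\psi$ is supported in a finite subset of $\Gamma$, and with new polynomials $f_v$ we have
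\begin{equation}\label{e:exp}
P(\xi)\hat\phi(\xi)=\sum_vf_v(\xi)e^{-i\langle v,\xi\rangle}.
\end{equation}

Cancel any factor common to $P$ and all the $f_v$. Let $P_0$ be an irreducible factor of $P$. Its zero set in $\bC^d$ is an irreducible cone, on which some $f_v$ does not vanish identically. Suppose that no form $\langle v-v',\xi\rangle$ with $v\ne v'$ vanishes identically on this cone. Then the cone contains a point $\xi$ at which the numbers $\langle v,\xi\rangle$ are distinct and some $f_v(\xi)$ is nonzero. By \eqref{e:exp},
\[
\sum_vf_v(z\xi)e^{-iz\langle v,\xi\rangle}=0\qquad(z\in\bC),
\]
contrary to the independence of distinct exponentials over $\bC[z]$. So $P_0$ is a multiple of one of the forms $\langle v-v',\xi\rangle$.

Thus $\partial_{w_1}\cdots\partial_{w_m}\phi$ is supported on finitely many rational points, for suitable nonzero rational vectors $w_i$. By adding further vectors and changing signs we may assume that the $w_i$ span $\bR^d$ and lie in an open half-space. Since $\phi$ has compact support, it is the convolution of this finitely supported distribution with the truncated power. So $\phi$ is a finite sum of derivatives of rational translates of the truncated power, and the theorem follows.
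\end{proof}

\end{document}
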